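# Sharp stability and minimax rates for the diffusivity from low-frequency data, up to the boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** A reflected diffusion with generator $\nabla\cdot(f\nabla)$ in a smooth bounded domain of $\mathbb R^d$ is observed at times $0,D,\dots,ND$, with $D$ fixed. We determine the minimax $L^2$ rate for estimating $f\in H^s$, without assuming that $f$ is known near the boundary. On compact subsets the rate is $N^{-s/(2s+2+d)}$. On the whole domain it is the same for $d\ge3$, but it is $(\log N/N)^{s/(2s+4)}$ for $d=2$ and $N^{-s/(2s+4)}$ for $d=1$. We also show that the $H^2\to H^2$ distance between two transition operators is equivalent to a conormal $H^1$ distance between the diffusivities. These results improve the $L^1$ stability estimate and the rate $N^{-(s-1)/(2s+2+d)}$ of Alberti, Barnes, Jambhale and Nickl.

## 1. Introduction

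Let $\mathcal O\subset\mathbb R^d$ be a bounded connected open set with smooth boundary, normalised to have volume one. It need not be convex. Fix $D,U,f_{\min}>0$ and a real number $s$ with
$$s>1+d/2,\qquad\text{and}\qquad s\ge3\ \text{ if } d\ge2. \tag{S}$$
Put
$$\mathcal F=\{f\in H^s(\mathcal O): f\ge f_{\min},\ \|f\|_{H^s}\le U\}.$$
Let $A_f=-\nabla\cdot(f\nabla)$ with Neumann boundary conditions, let $P_f=e^{-DA_f}$, and let $p_f(x,y)$ be the kernel of $P_f$.

Under $\mathbb P_f$ we observe the stationary Markov chain $Y_0,\dots,Y_N$ with uniform initial law and transition density $p_f$. Thus $Y_i=X_{iD}$, where $X$ is the reflected diffusion with generator $-A_f$. For convex $\mathcal O$ and $f\in C^2$, it solves $dX_t=\nabla f(X_t)dt+\sqrt{2f(X_t)}\,dW_t+\nu(X_t)dL_t$.

### 1.1 Previous results

For $d=1$, Gobet, Hoffmann and Reiß [GHR] showed that the minimax $L^2$ rate on compact subintervals is $N^{-s/(2s+3)}$. A Bayesian counterpart is in [NS].

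For general $d$, Nickl [N] considered diffusivities that are known near the boundary. He proved a logarithmic stability estimate. Under a hot-spots type condition on the first eigenspace, he also proved $\|f-g\|_{L^2}\lesssim\|P_f-P_g\|_{H^2\to H^2}$. For $s>2d-1$ he estimated $P_f$ in the $H^2\to H^2$ norm at rate $N^{-(s-1)/(2s+2+d)}$.

Alberti, Barnes, Jambhale and Nickl [ABJN] avoided the hot-spots condition. They proved:

* the estimate $\|f-g\|_{L^1}\lesssim\|P_f-P_g\|_{H^2\to H^2}$, if $f=g$ outside a fixed compact set and $s>\max(d,2+d/2)$;
* posterior contraction for $f$ in $L^1$ at rate $N^{-(s-1)/(2s+2+d)}$, if $\mathcal O$ is convex, $f$ is known near $\partial\mathcal O$ and $s>\max(2d-1,2+d/2)$;
* optimality of Nickl's rate for $P_f$ on smooth convex domains, in the same range of $s$.

To my knowledge these are the best general results for $d\ge2$, and the minimax rate for $f$ was unknown in every dimension $d\ge2$.

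Two recent preprints are related. The planar hot spots theorem of [O] bears on Nickl's condition for constant diffusivity. Lin and Lin [LL] prove $L^2$ Lipschitz stability for a different experiment, with a designed Dirichlet input and known boundary values of the coefficient.

### 1.2 New results

Write $\|\cdot\|$ for the $L^2$ norm. Let $\rho=\operatorname{dist}(\cdot,\partial\mathcal O)$, and fix $\rho_0>0$ so that $\{\rho\le2\rho_0\}$ is a smooth collar of the boundary. In the collar let $\nabla_{\rm tan}h=\nabla h-(\nabla\rho\cdot\nabla h)\nabla\rho$. Define the conormal norm by
$$\|h\|_{\rm co}^2=\|h\|^2+\|\rho\nabla h\|^2+\|\nabla_{\rm tan}h\|^2_{L^2(\rho<\rho_0)}.$$
It dominates the $L^2(\mathcal O)$ norm, and the $H^1$ norm on every relatively compact subdomain.

Implicit constants depend only on $\mathcal O,D,s,U,f_{\min}$, and on the objects $\chi,K,f_*$ below when these occur.

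**Theorem 1 (stability).** For all $f,g\in\mathcal F$:

(a) $\ \|f-g\|_{\rm co}\simeq\|P_f-P_g\|_{H^2\to H^2}$.

(b) For every $\chi\in C_c^\infty(\mathcal O)$, $\ \|\chi(f-g)\|_{H^{-1}(\mathbb R^d)}\lesssim\|P_f-P_g\|_{L^2\to L^2}$.

Since (a) is two-sided, its norm cannot be improved. Part (b) is also sharp: when $f-g$ is supported in a fixed compact set, the converse inequality holds ([N, Theorem 11], or Lemma 5 below).

For the lower bounds we assume that $\mathcal F$ is nondegenerate, meaning that some $f_*$ satisfies $\min f_*>f_{\min}$ and $\|f_*\|_{H^s}<U$. Put
$$
r_N=\begin{cases}N^{-s/(2s+4)},&d=1,\\ (\log N/N)^{s/(2s+4)},&d=2,\\ N^{-s/(2s+2+d)},&d\ge3.\end{cases}
$$

**Theorem 2 (minimax rates).** For all large $N$, with infima over all estimators:

(a) $\displaystyle\ \inf_{\hat f}\sup_{f\in\mathcal F}\mathbb E_f\|\hat f-f\|_{L^2(\mathcal O)}^2\simeq r_N^2$.

(b) For every compact $K\subset\mathcal O$ with nonempty interior,
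$$\inf_{\hat f}\sup_{f\in\mathcal F}\mathbb E_f\|\hat f-f\|_{L^2(K)}^2\simeq N^{-2s/(2s+2+d)}.$$
The lower bound in (b) holds even if $f$ is known to equal $f_*$ outside $K$.

**Corollary 3 (Nickl's posterior is rate optimal).** Assume the setting of [ABJN, Corollary 2.3]. That is, $\mathcal O$ is convex, $s>\max(2d-1,2+d/2)$, the truth $f_0\in H^s$ satisfies $\inf f_0>1/4$ and equals $1/2$ outside a given compact set, and $\Pi$ is the associated Gaussian series prior [N, (17)], of dimension $\simeq N^{d/(2s+2+d)}$. Then for some $M$,
$$\Pi\big(\|f-f_0\|_{L^2}>MN^{-s/(2s+2+d)}\mid Y_0,\dots,Y_N\big)\to0\quad\text{in }\mathbb P_{f_0}\text{-probability}.$$

**Corollary 4 (the transition operator).** For every $\varepsilon>0$ there is $c>0$ such that
$$\liminf_{N\to\infty}\inf_{\hat P}\sup_{f\in\mathcal F}\mathbb P_f\big(\|\hat P-P_f\|_{H^2\to H^2}>cN^{-(s-1)/(2s+2+d)}\big)\ge1-\varepsilon.$$
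For $d\ge3$ this rate is attained under (S) alone, so the condition $s>2d-1$ is not needed.

### 1.3 Method and credit

We use Nickl's pseudo-linearisation identity. We also use the idea, due to Alberti and used in [ABJN], of approximating a prescribed function by finitely many eigenfunctions. Here the approximation is in $C^2$ up to the boundary. This lets us solve algebraically for $f-g$ and its conormal derivatives, in the spirit of coefficient reconstruction from several solutions [BU].

The statistical part rests on the test functions of Section 5. At resolution $1/R$, a coefficient with tangential frequency $\xi$ at depth $n/R$ is estimated with variance $\lesssim N^{-1}R^4(1+|\xi|+n)^{-2}$. Summing over $(\xi,n)\in\mathbb Z^{d-1}\times\mathbb N$ gives the three regimes.

The estimator iterates a one-step correction in the style of Le Cam, using eigenfunction estimating equations related to [KS]. It depends on $s,U,f_{\min}$, and no claim is made about its computational cost.

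## 2. Preliminaries

A subscript $\nu$ on a function space imposes $\partial_\nu u=0$ on $\partial\mathcal O$. Hölder norms are taken up to the boundary. Fix $\alpha\in(0,1)$ with $H^s\subset C^{1,\alpha}$. We use the following standard facts, which hold uniformly in $g\in\mathcal F$; see [RS] and [ADN].

**(E1)** Since $s-1>d/2$, elements of $H^{s-1}$ are bounded multipliers on $H^\sigma$ for $0\le\sigma\le s-1$. The norm $\|1/a\|_{H^{s-1}}$ is bounded in terms of $\|a\|_{H^{s-1}}$ and $\inf|a|>0$. This holds on $\mathcal O$ and on boxes. For $d\ge2$ we may take $\sigma=2$, which is the only use of $s\ge3$.

**(E2)** The semigroup $e^{-\tau A_g}$ is positive and contracts $L^\infty$. The domain of $A_g$ is $H^2_\nu$. For $v$ in this domain,
$$\|v\|_{H^j}\simeq\|(1+A_g)^{j/2}v\|\quad(j=1,2),$$
$$\|v\|_{C^1}\lesssim\|(1+A_g)v\|_\infty,\qquad \|v\|_{C^2}\lesssim\|(1+A_g)v\|_{C^{\alpha/2}}.$$
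The last two bounds follow from the $W^{2,p}$ and Schauder estimates.

**(E3)** Let $(\lambda_k,e_k)_{k\ge0}$ be the ordered eigenpairs of $A_g$, with $(e_k)$ orthonormal and $e_0=1$. For $k\ge1$,
$$\lambda_k\simeq k^{2/d},\qquad \|e_k\|_{C^2}\lesssim\|e_k\|_{H^{s+1}}\lesssim\lambda_k^{s+2}.$$
The first bound follows from min-max and Weyl's law. For the second, apply (E1) and Neumann regularity to $-\Delta e_k=(\lambda_ke_k+\nabla g\cdot\nabla e_k)/g$. This gives $\|e_k\|_{H^{\sigma+2}}\lesssim\lambda_k\|e_k\|_{H^{\sigma+1}}$ for $0\le\sigma\le s-1$, and we iterate.

Throughout, $(\lambda_k,e_k)$ refers to $g$. In this section $h=f-g$, with $f,g\in\mathcal F$. Define
$$T_uh=\nabla\cdot(h\nabla u),\qquad B_k(\mu)=\int_0^De^{-(D-\tau)\lambda_k-\tau\mu}\,d\tau=\frac{e^{-D\lambda_k}-e^{-D\mu}}{\mu-\lambda_k}.$$
Since $T_{e_k}h=(\lambda_k-A_f)e_k$, we obtain the pseudo-linearisation identity of [N]:
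$$(P_f-P_g)e_k=B_k(A_f)T_{e_k}h. \tag{1}$$
Equivalently, for $w\in L^2$,
$$\langle(P_g-P_f)e_k,w\rangle=\int h\,\nabla e_k\cdot\nabla B_k(A_f)w. \tag{2}$$
For any fixed $\kappa$, the integral formula gives
$$B_k(\mu)\simeq(1+\mu)^{-1}\qquad(\mu\ge0,\ k\le\kappa). \tag{3}$$
Constants may depend on $\kappa$, which is fixed in Section 3.

Finally, set
$$[h]=\sup\Big\{\Big|\int h\,\nabla u\cdot\nabla v\Big|:\ u\in H^{s+1}_\nu,\ v\in H^2_\nu,\ \|u\|_{H^{s+1}}\le1,\ \|v\|_{H^2}\le1\Big\}.$$
Since $H^{s+1}\subset C^2$, we have $[h]\lesssim\|h\|_{H^1(\mathcal O)^*}\le\|h\|$.

**Lemma 5.** $\ \|P_f-P_g\|_{HS}\lesssim[h]$ and $\|P_f-P_g\|_{L^2\to H^2}\lesssim\|h\|_{\rm co}$.

*Proof.* Let $(\mu_l,\tilde e_l)$ be the eigenpairs of $A_f$, and let $m_{kl}=\int h\nabla e_k\cdot\nabla\tilde e_l$. By (2), the matrix entries of $P_g-P_f$ in these two bases are $B_k(\mu_l)m_{kl}$. They vanish if $k=0$ or $l=0$. For $k,l\ge1$, splitting the integral at $D/2$ gives
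$$B_k(\mu_l)\le e^{-D\lambda_k/2}\mu_l^{-1}+e^{-D\mu_l/2}\lambda_k^{-1}.$$
Testing with $v=\sum_lc_l\mu_l^{-1}\tilde e_l$ gives $\sum_l\mu_l^{-2}m_{kl}^2\lesssim[h]^2\|e_k\|_{H^{s+1}}^2$. The same holds with the two bases exchanged. Summing with (E3) proves the first bound.

For $u\in C^2_\nu$ we have $|\nabla\rho\cdot\nabla u|\lesssim\rho\|u\|_{C^2}$ in the collar. Hence $\|T_uh\|\lesssim\|u\|_{C^2}\|h\|_{\rm co}$. By Parseval's identity,
$$\|A_f(P_f-P_g)\|_{HS}^2\lesssim\sum_ke^{-D\lambda_k}\|T_{e_k}h\|^2+\sum_l\mu_l^2e^{-D\mu_l}\|T_{\tilde e_l}h\|^2\lesssim\|h\|_{\rm co}^2.$$
The range of $P_f-P_g$ consists of mean-zero elements of $H^2_\nu$. On these, $\|A_f\cdot\|\simeq\|\cdot\|_{H^2}$. ∎

**Lemma 6.** For $k\le\kappa$ and $v\in H^2_\nu$,
$$\|B_k(A_f)B_k(A_g)^{-1}v-v\|_{H^1}\lesssim\|h\|_\infty\|v\|_{H^1}.$$

*Proof.* Let $w=B_k(A_g)^{-1}v$. By (3), $\|(1+A_g)^{-1/2}w\|\lesssim\|v\|_{H^1}$.

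Let $\Gamma$ be the boundary of the sector $|\arg(\zeta+\frac12)|\le\pi/4$. For $\zeta\in\Gamma\cup\{-1\}$ and $\mu\ge0$ we have $|\mu-\zeta|\gtrsim1+\mu$. Write $G_f=(A_f-\zeta)^{-1}$. For $\phi\in L^2$, the resolvent identity gives
$$\Big|\int\phi\,(G_f-G_g)w\Big|=\Big|\int h\,\nabla G_gw\cdot\nabla G_f\phi\Big|\lesssim\|h\|_\infty\|v\|_{H^1}\|(1+A_f)^{-1/2}\phi\|.$$
Thus $\|(G_f-G_g)w\|_{H^1}\lesssim\|h\|_\infty\|v\|_{H^1}$, uniformly in such $\zeta$.

Now write $B_k(\zeta)=e^{-D\lambda_k}(1+\zeta)^{-1}+\tilde B_k(\zeta)$. The function $\tilde B_k$ is holomorphic near the sector and is $O((1+|\zeta|)^{-2})$ on it. Apply the resolvent bound at $\zeta=-1$ to the first term. Apply it under the Cauchy integral over $\Gamma$ to the second. This bounds $(B_k(A_f)-B_k(A_g))w$ as required. ∎

**Lemma 7.** Uniformly in $f,g\in\mathcal F$:

(i) $\|p_f\|_{C^1}\lesssim1$ and $0<c_0\le p_f\le C_0$.

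(ii) $\operatorname{Var}_f\big(n^{-1}\sum_{i=1}^n\Phi(Y_{i-1},Y_i)\big)\lesssim n^{-1}\|\Phi\|^2_{L^2(\mathcal O^2)}$.

(iii) The laws of $(Y_0,\dots,Y_N)$ satisfy $\mathrm{KL}(\mathbb P_f,\mathbb P_g)\lesssim N[f-g]^2$.

*Proof.* (i) The upper bounds follow from the eigenfunction expansion and (E3). For each $y\in\overline{\mathcal O}$, the heat kernel is, at positive times, a nonnegative classical solution of the Neumann heat equation with integral one. The strong maximum principle and Hopf's lemma give $p_f>0$ on $\overline{\mathcal O}^2$.

The set $\mathcal F$ is compact in $L^2$. By Lemma 5 and the $C^1$ bound, $f\mapsto p_f$ is continuous from this set into $C(\overline{\mathcal O}^2)$. So the lower bound is uniform.

(ii) Let $\Phi_i$ be the centred $i$-th summand. Put $a(y)=\mathbb E_f[\Phi_1\mid Y_1=y]$ and $b(y)=\mathbb E_f[\Phi_1\mid Y_0=y]$. For $j>i$,
$$|\mathbb E_f\Phi_i\Phi_j|=|\langle a,P_f^{j-i-1}b\rangle|\le e^{-D\mu_1(j-i-1)}\,\mathbb E_f\Phi_1^2.$$
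Sum over $i,j$, using $\mu_1\gtrsim1$ and $\mathbb E_f\Phi_1^2\le C_0\|\Phi\|^2$.

(iii) The divergence is $N\iint p_f\log(p_f/p_g)\le N\iint(p_f-p_g)^2/p_g$. Apply (i) and Lemma 5. ∎

## 3. What finitely many eigenfunctions determine

**Lemma 8.** Let $u\in C^\infty_\nu(\overline{\mathcal O})$ and $\varepsilon>0$. There is $\kappa$ such that, for every $g\in\mathcal F$, some $\tilde u\in\operatorname{span}(e_0,\dots,e_\kappa)$ satisfies $\|u-\tilde u\|_{C^2}\le\varepsilon$.

*Proof.* The function $F=(1+A_g)u$ is bounded in $C^\alpha$, uniformly in $g$. We approximate it in $C^{\alpha/2}$ in four steps. Each step has error at most $\varepsilon$ and parameters independent of $g$. We use $\|\cdot\|_{C^{\alpha/2}}\lesssim\|\cdot\|_\infty^{1-\alpha/2}\|\cdot\|_{C^1}^{\alpha/2}$.

1. Extension and mollification give a smooth approximation $F_1$ with $\|F_1\|_{C^3}\le C_\varepsilon$.

2. Take $\phi\in C_c^\infty(-1,1)$ with $\phi(t)=t$ near $0$. Put $F_2=F_1-\eta\,\phi(\rho/\eta)\,\nabla\rho\cdot\nabla F_1$, so that $\partial_\nu F_2=0$. The correction is $O_\varepsilon(\eta)$ in $L^\infty$ and $O_\varepsilon(1)$ in $C^1$. Fix $\eta$ small.

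3. Put $F_3=e^{-\tau A_g}F_2$. By (E2), $\|F_3-F_2\|_\infty\le\tau\|A_gF_2\|_\infty$ and $\|F_3-F_2\|_{C^1}\lesssim\|(1+A_g)F_2\|_\infty$. Fix $\tau$ small.

4. By (E3), the series $F_3=\sum_ke^{-\tau\lambda_k}\langle F_2,e_k\rangle e_k$ converges in $C^1$, uniformly in $g$. Let $F_4$ be its partial sum up to a large $\kappa$.

By (E2), $\tilde u=(1+A_g)^{-1}F_4$ satisfies $\|u-\tilde u\|_{C^2}\lesssim\varepsilon$. Rescale $\varepsilon$. ∎

The coefficients $\langle\tilde u,e_k\rangle$ are bounded uniformly in $g$, because $\|\tilde u\|$ is.

**Definition.** A vector $\mathbf v=(v_1,\dots,v_\kappa)\in(H^2_\nu)^\kappa$ *represents* a linear functional $\ell$ at $g$ if
$$\ell(h)=\sum_{k=1}^\kappa\int h\,\nabla e_k\cdot\nabla v_k\qquad\text{for all }h\in H^1(\mathcal O).$$
In that case, (2) with $w=B_k(A_f)^{-1}v_k$ and (3) give
$$|\ell(f-g)|\lesssim\|\mathbf v\|_{H^2}\|P_f-P_g\|_{L^2\to L^2}. \tag{4}$$

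### 3.1 The case $d=1$

Take $\mathcal O=(0,1)$. Apply Lemma 8 to $u=\cos\pi x$ with small $\varepsilon$. Both $u'$ and $\tilde u'$ vanish at the endpoints, so $|u'-\tilde u'|\le\varepsilon\rho$. Hence
$$-\tilde u'\simeq\rho,\qquad|\tilde u''|\lesssim1. \tag{5}$$
Let $q\in H^1$ have compact support in $(0,1)$. The functional $h\mapsto\int hq$ is represented by $v_k(x)=\langle\tilde u,e_k\rangle\int_0^xq/\tilde u'$. This vector is linear in $q$, and
$$\|\mathbf v\|_{H^1}\lesssim\|q/\rho\|,\qquad\|\mathbf v\|_{H^2}\lesssim\|q'/\rho\|+\|q/\rho^2\|. \tag{6}$$

### 3.2 The case $d\ge2$

Near $x_0\in\overline{\mathcal O}$ we use coordinates $y=(z,t)\in\mathbb R^{d-1}\times\mathbb R$ on a box $Q$ with size parameter $\delta\le1/4$.

* *Interior chart* ($x_0\in\mathcal O$). Take $y=x-x_0+(0,\frac12)$ and $Q=(-\delta,\delta)^{d-1}\times(\frac12-\delta,\frac12+\delta)$.
* *Boundary chart* ($x_0\in\partial\mathcal O$). Take $t=\rho(x)$, let $z$ be coordinates of the nearest boundary point, centred at $x_0$, and let $Q=(-\delta,\delta)^{d-1}\times(0,\delta)$.

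We identify $Q$ with its image in $\mathcal O$. In both cases the Euclidean metric has the form $dt^2+\sum\gamma_{ij}dz_idz_j$, and $dx=\mathsf j\,dy$ with $\mathsf j$ smooth and positive.

A *cut-off for $Q$* is a function $\chi\in C^\infty(\overline{\mathcal O})$ supported in $Q$, together with the open face $t=0$ in the case of a boundary chart. Put
$$Z_0=I,\qquad Z_i=\partial_{z_i}\ \ (1\le i<d),\qquad Z_d=t\partial_t.$$
For $u\in C^2_\nu$ we have, on $Q$,
$$T_uh=\sum_{i=0}^dJ_i[u]\,Z_ih, \tag{7}$$
where
$$J_0[u]=\Delta u,\qquad J_i[u]=\sum_j\gamma^{ij}\partial_{z_j}u\ \ (1\le i<d),\qquad J_d[u]=t^{-1}\partial_tu.$$
In a boundary chart, the Neumann condition gives $J_d[u](z,t)=\int_0^1\partial_t^2u(z,\theta t)\,d\theta$. The dilation $t\mapsto\theta t$ has norm $O(\theta^{-1/2})$ on $H^\sigma(Q)$ for $\sigma\ge0$. This follows from the chain rule for integer $\sigma$, and from interpolation in general. Therefore, in either type of chart,
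$$\|J_i[u]\|_{L^\infty(Q)}\lesssim\|u\|_{C^2},\qquad\|J_i[u]\|_{H^{s-1}(Q)}\lesssim\|u\|_{H^{s+1}}. \tag{8}$$

**Lemma 9.** Every $x_0\in\overline{\mathcal O}$ has a chart $Q$ and an integer $\kappa$, both independent of $g\in\mathcal F$, with the following properties.

(a) There are functions $c_{ik}$, depending on $g$, with $\|c_{ik}\|_{H^{s-1}(Q)}\lesssim1$ and
$$Z_ih=\sum_{k=1}^\kappa c_{ik}\,T_{e_k}h\quad\text{on }Q,\qquad0\le i\le d,\ h\in H^1.$$

(b) Let $\chi$ be a cut-off for $Q$, and let $b_0,\dots,b_d\in H^2(Q)$. In a boundary chart assume $b_i=\partial_tb_i=0$ at $t=0$. Then
$$h\mapsto\sum_{i=0}^d\int_Qb_i\,Z_i(\chi h)\,dy$$
is represented at $g$ by a vector $\mathbf v$ that is linear in $(b_i)$ and satisfies $\|\mathbf v\|_{H^j}\lesssim\sum_i\|b_i\|_{H^j}$ for $j=1,2$.

*Proof.* (a) Let $u_0,\dots,u_d$ be the functions
$$z_1^2,\quad z_1,\dots,z_{d-1},\quad t^2,$$
each multiplied by a product $\chi_1(z)\chi_2(t)$ of smooth functions with small support that equal one near the coordinates of $x_0$. Then $u_j\in C^\infty_\nu(\overline{\mathcal O})$.

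At $x_0$, the vectors $(J_0,\dots,J_d)[u_j]$ are
$$(2\gamma^{11},0,\dots,0),\qquad(*,\gamma^{1j},\dots,\gamma^{d-1,j},0)\ \ (1\le j<d),\qquad(*,0,\dots,0,2).$$
They are linearly independent. Choose $\delta$ so that the matrix $(J_i[u_j])$ is invertible on $\overline Q$.

Apply Lemma 8 to each $u_j$ with small $\varepsilon$. By (8) and (E3), the matrix $(J_i[\tilde u_j])$ has determinant bounded away from zero and entries bounded in $H^{s-1}(Q)$, uniformly in $g$. By Cramer's rule and (E1), its inverse is bounded in $H^{s-1}(Q)$.

Solve the $d+1$ equations (7), with $u=\tilde u_j$, for the $Z_ih$. Then substitute $T_{\tilde u_j}=\sum_{k=1}^\kappa\langle\tilde u_j,e_k\rangle T_{e_k}$.

(b) Put $a_0=\chi b_0+\sum_{i\ge1}(Z_i\chi)b_i$, and $a_i=\chi b_i$ for $i\ge1$. These functions lie in $H_0^2(Q)$, and the functional equals $\sum_i\int_Qa_iZ_ih\,dy$. By (a) and an integration by parts, it is represented by $v_k=-\mathsf j^{-1}\sum_ic_{ik}a_i$, extended by zero. The bounds follow from (E1). ∎

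From now on all charts are as in Lemma 9. Each argument uses finitely many of them, and $\kappa$ denotes the largest of the corresponding integers.

## 4. Proofs of Theorem 1 and Corollary 3

Let $h=f-g$.

**Theorem 1(a).** Lemma 5 gives $\|P_f-P_g\|_{H^2\to H^2}\lesssim\|h\|_{\rm co}$. Conversely, (1), (3), (E2) and (E3) give, for $k\le\kappa$,
$$\|T_{e_k}h\|\simeq\|(P_f-P_g)e_k\|_{H^2}\lesssim\|P_f-P_g\|_{H^2\to H^2}.$$
It remains to show that $\|h\|_{\rm co}\lesssim\sum_{k\le\kappa}\|T_{e_k}h\|$.

For $d\ge2$, cover $\overline{\mathcal O}$ by finitely many charts, including their faces $t=0$. Then $\|h\|_{\rm co}\lesssim\sum_Q\sum_i\|Z_ih\|_{L^2(Q)}$, and Lemma 9(a) applies.

For $d=1$, the function $w=h\tilde u'$ lies in $H^1_0(0,1)$, and $w'=T_{\tilde u}h$. Hardy's inequality and (5) give $\|h\|\lesssim\|w/\rho\|\lesssim\|w'\|$. Then also $\|\rho h'\|\lesssim\|w'-h\tilde u''\|\lesssim\|w'\|$.

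**Theorem 1(b).** For $d\ge2$, a partition of unity reduces the claim to a cut-off $\chi$ for an interior chart. There $t\simeq1$. Lemma 9(b), with one nonzero $b_i$ at a time, and (4) give
$$\|\chi h\|_{H^{-2}(\mathbb R^d)}+\|\nabla(\chi h)\|_{H^{-2}(\mathbb R^d)}\lesssim\|P_f-P_g\|_{L^2\to L^2}.$$
By Plancherel's theorem, the left side is equivalent to $\|\chi h\|_{H^{-1}(\mathbb R^d)}$.

For $d=1$, apply (4) and (6) with $q=\chi\phi$, where $\|\phi\|_{H^1(\mathbb R)}\le1$. ∎

**Corollary 3.** We use the contraction result proved in [N, §3.6.2], the argument that also underlies [ABJN, Corollary 2.3]. It states that, for some $M'$, the posterior mass of
$$\big\{f:\ \|f\|_{H^s}\le M',\ \ \|P_f-P_{f_0}\|_{L^2\to L^2}\le M'N^{-(s+1)/(2s+2+d)}\big\}$$
tends to one in $\mathbb P_{f_0}$-probability.

Every prior draw satisfies $f\ge1/4$ and $f=f_0=1/2$ outside a fixed compact set. Choose $\chi=1$ on that set. On the displayed event, interpolation and Theorem 1(b) give
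$$\|f-f_0\|\lesssim\|f-f_0\|_{H^{-1}(\mathbb R^d)}^{s/(s+1)}\,\|f-f_0\|_{H^s}^{1/(s+1)}\lesssim N^{-s/(2s+2+d)}.\qquad∎$$

## 5. Test functions up to the boundary

For $R\ge2$ put
$$V(R)=\begin{cases}R^4,&d=1,\\R^4\log R,&d=2,\\R^{d+2},&d\ge3.\end{cases}$$
We write $|c|$ for the Euclidean norm of a coefficient vector $c$.

**Proposition 10.** For each integer $R\ge2$ there are finitely many functionals $\ell_\iota$ and functions $\psi_\iota\in L^2$, independent of $g$, such that
$$\Big\|\sum_\iota c_\iota\psi_\iota\Big\|\lesssim|c|,\qquad\Big\|h-\sum_\iota\ell_\iota(h)\psi_\iota\Big\|\lesssim R^{-s}\|h\|_{H^s}. \tag{9}$$
At each $g\in\mathcal F$, the $\ell_\iota$ are represented by vectors $\mathbf v_\iota$ satisfying
$$\sum_\iota\|\mathbf v_\iota\|_{H^2}^2\lesssim V(R),\qquad\Big\|\sum_\iota c_\iota\mathbf v_\iota\Big\|_{H^1}\lesssim R|c|. \tag{10}$$

*Local version.* Suppose the approximation in (9) is required only in $L^2(K)$, for a compact $K\subset\mathcal O$. Then $V(R)$ can be replaced by $R^{d+2}$. If $d=1$, the bound $R|c|$ can at the same time be replaced by $|c|$.

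*Proof.* Fix an integer $m>s$. Let $\pi_0,\dots,\pi_{m-1}$ be an orthonormal basis of the polynomials of degree $<m$ in $L^2(0,1)$. Choose $q_0,\dots,q_{m-1}\in C_c^\infty(0,1)$ with $\int\pi_iq_j=\delta_{ij}$. Extend all these functions by zero, and set
$$\pi_{nj}(t)=R^{1/2}\pi_j(Rt-n),\qquad q_{nj}(t)=R^{1/2}q_j(Rt-n),\qquad0\le n<R.$$
The operator $\Pi^tH=\sum_{n,j}\langle H,q_{nj}\rangle\pi_{nj}$ is bounded on $L^2(0,1)$, uniformly in $R$. It reproduces polynomials of degree $<m$ on each cell $(n/R,(n+1)/R)$. The Bramble–Hilbert lemma gives $\|H-\Pi^tH\|\lesssim R^{-m}\|\partial_t^mH\|$.

**The case $d=1$.** Take $\ell_{nj}(h)=\int hq_{nj}$ and $\psi_{nj}=\pi_{nj}$. Interpolation between $L^2$ and $H^m$ gives (9).

On the support of $q_{nj}$ we have $\rho\gtrsim\min(n+1,R-n)/R$. So (6) gives
$$\|\mathbf v_{nj}\|_{H^2}\lesssim\frac{R^2}{\min(n+1,R-n)},\qquad\Big\|\sum c_{nj}\mathbf v_{nj}\Big\|_{H^1}\lesssim R|c|.$$
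This proves (10). For the local version keep only the cells that meet $K$. On the supports of the corresponding $q_{nj}$ we have $\rho\gtrsim1$, and (6) gives both improvements.

**The case $d\ge2$.** Take a finite partition of unity on $\overline{\mathcal O}$ by cut-offs $\chi$ for charts $Q$. We construct a family that approximates $H=\chi h$ in one chart, and then take the union of these families. Regard $Q$ as a subset of $\mathcal M=(\mathbb R/\mathbb Z)^{d-1}\times(0,1)$, and extend $H$ by zero.

*Step 1: approximation.* The functions
$$E_\xi(z)=\cos(2\pi\xi\cdot z)+\sin(2\pi\xi\cdot z),\qquad\xi\in\mathbb Z^{d-1},$$
form an orthonormal basis on the torus, and $\partial_{z_i}E_\xi=2\pi\xi_iE_{-\xi}$. For $\iota=(\xi,n,j)$ with $|\xi|\le R$, put
$$\ell_\iota(h)=\int_{\mathcal M}H\,E_\xi\,q_{nj}\,dy,\qquad\psi_\iota=1_Q\,E_\xi\,\pi_{nj}.$$
The first bound in (9) follows from orthonormality.

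Let $\Pi^z$ be the Fourier projection onto $|\xi|\le R$. Then $\sum\ell_\iota(h)\psi_\iota=1_Q\Pi^z\Pi^tH$. The operator
$$I-\Pi^z\Pi^t=(I-\Pi^z)+\Pi^z(I-\Pi^t)$$
has norm $O(1)$ on $L^2(\mathcal M)$, and norm $O(R^{-m})$ from $H^m(\mathcal M)$ to $L^2(\mathcal M)$. Interpolation gives the second bound in (9).

*Step 2: a Hardy operator.* Let $\beta=3+|\xi|$. For $q\in C_c^\infty(0,1)$ define
$$a(t)=\mathcal H_\beta q(t)=\int_1^\infty\theta^{-\beta-1}q(\theta t)\,d\theta=t^\beta\int_t^1\tau^{-\beta-1}q(\tau)\,d\tau.$$
Then $\beta a-ta'=q$. The function $a$ vanishes near $1$ and is a multiple of $t^\beta$ near $0$. In particular $a(0)=a'(0)=0$.

For integers $i,l\ge0$ with $i+l\le2$, Minkowski's inequality in the first integral gives
$$\|t^{-l}a^{(i)}\|\le\frac{\|t^{-l}q^{(i)}\|}{\beta+\frac12-i-l}\le\frac2\beta\,\|t^{-l}q^{(i)}\|. \tag{11}$$
Since $ta''=(\beta-1)a'-q'$, the case $i=l=1$ also gives
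$$\|a''\|\le3\|q'/t\|. \tag{12}$$

*Step 3: representation.* Integration by parts in $t$ gives
$$\int_{\mathcal M}HE_\xi q=\int_{\mathcal M}E_\xi\,a\,\big((\beta+1)H+Z_dH\big).$$
In the first term write $E_\xi=(1-\Delta_z)E_\xi/(1+4\pi^2|\xi|^2)$ and integrate by parts once in $z$. With $\varpi=(\beta+1)/(1+4\pi^2|\xi|^2)$, we obtain
$$\int_{\mathcal M}HE_\xi q=\sum_{i=0}^d\int_Qb_i\,Z_iH\,dy,$$
where
$$b_0=\varpi E_\xi a,\qquad b_i=2\pi\xi_i\varpi E_{-\xi}a\ \ (1\le i<d),\qquad b_d=E_\xi a.$$
Each $b_i$ is a uniformly bounded multiple of $E_{\pm\xi}a$. Take $q=q_{nj}$, and let $\mathbf v_\iota$ be the vector supplied by Lemma 9(b).

*Step 4: the $H^2$ bound.* We have $\|q_{nj}^{(i)}\|\lesssim R^i$ and $\beta+n\lesssim R$. Also $t\gtrsim(n+1)/R$ on the support of $q_{nj}$. By (11) and (12),
$$\|\mathbf v_\iota\|_{H^2}\lesssim\beta^2\|a\|+\beta\|a'\|+\|a''\|\lesssim R+\min\Big(\frac{R^2}\beta,\frac{R^2}{n+1}\Big)\lesssim\frac{R^2}{1+|\xi|+n}.$$
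Hence
$$\sum_\iota\|\mathbf v_\iota\|_{H^2}^2\lesssim R^4\sum_{r=1}^{R}r^{d-3}\simeq V(R).$$

*Step 5: the $H^1$ bound.* Let $c_\xi=(c_{\xi nj})_{n,j}$ and $q_\xi=\sum_{n,j}c_{\xi nj}q_{nj}$. Since the cells are disjoint, $\|q_\xi\|\lesssim|c_\xi|$ and $\|q_\xi'\|\lesssim R|c_\xi|$. Linearity, orthogonality in $z$ and (11) give
$$\Big\|\sum_\iota c_\iota\mathbf v_\iota\Big\|_{H^1}^2\lesssim\sum_\xi\Big(\beta^2\|\mathcal H_\beta q_\xi\|^2+\|(\mathcal H_\beta q_\xi)'\|^2\Big)\lesssim R^2|c|^2.$$

*Step 6: the local version.* Use only interior charts, with cut-offs summing to one on $K$. Then $\ell_\iota=0$ unless $n+1\ge R/4$, and we discard the other indices. There remain $O(R^d)$ indices, and Step 4 gives $\|\mathbf v_\iota\|_{H^2}\lesssim R$ for each. ∎

## 6. Upper bounds in Theorem 2

Let $\mathcal N\subset\mathcal F$ be a finite $N^{-1}$-net of $\mathcal F$ in $L^2$. Ties are broken by a fixed ordering of $\mathcal N$, so all choices below are measurable. All $O_P$ statements are uniform in $f\in\mathcal F$.

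We use the following consequence of the Markov property and Lemma 7(i).

**(B)** Given $Y_0,\dots,Y_i$, the law of the block $(Y_{i+1},\dots,Y_{i+n})$ has density at most $C_0$ with respect to its stationary law.

### 6.1 One correction step

Fix $g\in\mathcal F$ and $R$. Let $\mathbf v_\iota=(v_{\iota k})_k$ be as in Proposition 10, and put $w_{\iota k}=B_k(A_g)^{-1}v_{\iota k}$. From a stationary block $Y_0,\dots,Y_n$ compute
$$\hat\ell_\iota=\frac1n\sum_{i=1}^n\sum_{k=1}^\kappa w_{\iota k}(Y_{i-1})\big(e^{-D\lambda_k}e_k(Y_{i-1})-e_k(Y_i)\big),\qquad g^+=g+\sum_\iota\hat\ell_\iota\psi_\iota.$$

**Lemma 11.** For $f,g\in\mathcal F$,
$$\big(\mathbb E_f\|g^+-f\|^2\big)^{1/2}\lesssim R^{-s}+\sqrt{V(R)/n}+R\,\|f-g\|^{2-d/(2s)}.$$
With the local version of Proposition 10, the same bound holds for the $L^2(K)$ loss with $R^{d+2}$ in place of $V(R)$. If $d=1$, the factor $R$ in the last term can then be omitted.

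*Proof.* Let $h=f-g$. By (9),
$$\|g^+-f\|\lesssim R^{-s}+\big|(\hat\ell_\iota-\mathbb E_f\hat\ell_\iota)_\iota\big|+\big|(\mathbb E_f\hat\ell_\iota-\ell_\iota(h))_\iota\big|.$$
The functions $e_1,\dots,e_\kappa$ are bounded, and $\|w_{\iota k}\|\lesssim\|v_{\iota k}\|_{H^2}$. So Lemma 7(ii) and (10) give $\sum_\iota\operatorname{Var}_f\hat\ell_\iota\lesssim V(R)/n$.

Next, $\mathbb E_f\hat\ell_\iota=\sum_k\langle(P_g-P_f)e_k,w_{\iota k}\rangle$. For $|c|=1$ put $\mathbf v=\sum c_\iota\mathbf v_\iota$. By (2),
$$\sum_\iota c_\iota\big(\mathbb E_f\hat\ell_\iota-\ell_\iota(h)\big)=\sum_k\int h\,\nabla e_k\cdot\nabla\big(B_k(A_f)B_k(A_g)^{-1}v_k-v_k\big).$$
By Lemma 6 and (10), this is $\lesssim R\|h\|\|h\|_\infty$. Take the supremum over $c$, and use the Gagliardo–Nirenberg inequality
$$\|h\|_\infty\lesssim\|h\|^{1-d/(2s)}\|h\|_{H^s}^{d/(2s)}.$$
The local statement has the same proof. ∎

### 6.2 A pilot estimator

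We use a block $Y_0,\dots,Y_n$ with $n\simeq N$. Let $(\phi_j)$ be the orthonormal Neumann eigenbasis of the Laplacian, let $L=\lceil N^{1/4}\rceil$, and put
$$\hat p=\sum_{j,l\le L}\Big(\frac1n\sum_{i=1}^n\phi_j(Y_{i-1})\phi_l(Y_i)\Big)\phi_j\otimes\phi_l.$$
Lemma 7(ii) bounds the variance. The $H^1$ bound on $p_f$ from Lemma 7(i) bounds the bias. Together they give
$$\mathbb E_f\|\hat p-p_f\|^2\lesssim L^2/n+L^{-2/d}.$$

Let $g_0$ minimise $\|\hat p-p_g\|$ over $g\in\mathcal N$. By Lemma 5,
$$\|P_f-P_{g_0}\|_{HS}\le2\|\hat p-p_f\|+C/N=O_P(N^{-1/(4d)}).$$
For every integer $R\ge2$, the bounds (4), (9) and (10) give
$$\|f-g_0\|\lesssim R^{-s}+V(R)^{1/2}\|P_f-P_{g_0}\|_{HS}.$$
Take $R=\lceil N^\theta\rceil$, with $\theta=\theta(s,d)>0$ small. We obtain
$$\|g_0-f\|=O_P(N^{-\theta s}). \tag{13}$$

### 6.3 Iteration

By (S),
$$\gamma:=\frac{2s-d/2}{s+1}>1.$$
Let $R_*=r_N^{-1/s}$. In every dimension, $V(R_*)/N\simeq R_*^{-2s}$. Fix an integer $J$ with $\theta\gamma^J\ge1$, and put
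$$R_j=\big\lceil\min(N^{\theta\gamma^j},R_*)\big\rceil,\qquad0\le j\le J.$$
Then $R_{j+1}\lesssim R_j^\gamma$, $\ V(R_j)/N\lesssim R_j^{-2s}$ and $R_J\simeq R_*$.

Split the sample into $J+2$ disjoint consecutive blocks of length $\simeq N$. Compute $g_0$ from the first block. Given $g_j$, apply the correction step with $g=g_j$ and $R=R_{j+1}$ to the next block. Let $g_{j+1}$ be the point of $\mathcal N$ nearest to the result $g_j^+$. Then
$$\|g_{j+1}-f\|\le2\|g_j^+-f\|+N^{-1}.$$

We claim that $\|g_j-f\|=O_P(R_j^{-s})$ for $0\le j\le J$. For $j=0$ this follows from (13). If it holds for $j$, then
$$R_{j+1}\|g_j-f\|^{2-d/(2s)}=O_P\big(R_{j+1}R_j^{-\gamma(s+1)}\big)=O_P(R_{j+1}^{-s}).$$
By (B), Lemma 11 applies conditionally on the earlier blocks, at the cost of a constant factor. The conditional Markov inequality then gives the claim for $j+1$. Hence
$$\|g_J-f\|=O_P(r_N). \tag{14}$$

For $d\ge3$, (14) also gives the local rate. For $d\le2$, apply one local correction step to $g_J$, using the last block and $R=\lceil N^{1/(2s+2+d)}\rceil$. The first two terms in Lemma 11 are $O(R^{-s})$. The last term is negligible:

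* If $d=2$, it is $O_P(R^{2-2s}\log N)=o_P(R^{-s})$, because $s>2$.
* If $d=1$, it is $O_P(N^{-(2s-1/2)/(2s+4)})=o_P(R^{-s})$, because $2s-\frac12>s+1$ and $\frac{s+1}{2s+4}>\frac s{2s+3}$.

So both rates in Theorem 2 are attained in probability.

### 6.4 From probability to risk

We use a majority vote over blocks, and combine confidence levels as in [DLLO]. Let $|\cdot|_*$ be either of the two losses, and let $\epsilon_n$ be the corresponding rate.

By §6.3 there are a constant $M$ and estimators $\tilde f_n$, based on $n$ consecutive observations, such that
$$\sup_{f\in\mathcal F}\mathbb P_f(|\tilde f_n-f|_*>M\epsilon_n)\le(16C_0)^{-1}\qquad\text{for all }n\ge2.$$
For bounded $n$ one uses a fixed element of $\mathcal F$ and enlarges $M$.

For each integer $1\le k\le N/2$, compute this estimator on each of $k$ disjoint blocks of length $n_k=\lfloor N/k\rfloor$. Let $\mathcal C_k$ be the set of $g\in\mathcal N$ that lie within $M\epsilon_{n_k}+N^{-1}$ of more than half of these $k$ estimates. Two majorities intersect, so the diameter of $\mathcal C_k$ is at most
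$$2M\epsilon_{n_k}+2/N\lesssim k\epsilon_N.$$

Fix $\bar f\in\mathcal N$ with $\|\bar f-f\|\le N^{-1}$. If $\bar f\notin\mathcal C_k$, then at least $k/2$ block estimates have error greater than $M\epsilon_{n_k}$. By (B) and a union bound,
$$\mathbb P_f(\bar f\notin\mathcal C_k)\le2^k16^{-k/2}=2^{-k}.$$

Choose $\hat f\in\bigcap_{\hat k\le j\le N/2}\mathcal C_j$, where $\hat k\le N/2$ is the least index for which this intersection is nonempty. If there is no such index, take any point of $\mathcal N$.

Fix $k\le N/2$. With probability at least $1-2^{1-k}$, the point $\bar f$ belongs to every $\mathcal C_j$ with $j\ge k$. On this event $\hat k\le k$, so $\hat f,\bar f\in\mathcal C_k$. Therefore
$$\sup_{f\in\mathcal F}\mathbb P_f\big(|\hat f-f|_*>Ck\epsilon_N\big)\le2^{1-k}. \tag{15}$$
For $k>N/2$ this holds after enlarging $C$, because $\mathcal F$ is bounded. Summing the tail bound gives $\mathbb E_f|\hat f-f|_*^2\lesssim\epsilon_N^2$. This proves both upper bounds. ∎

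## 7. Lower bounds

### 7.1 A weighted Assouad argument

Suppose $\varphi_1,\dots,\varphi_M$ are smooth functions supported in a set $G\subset\mathcal O$. Suppose they are orthonormal for a fixed measure comparable to Lebesgue measure on $G$, and that
$$\Big\|\sum_jc_j\varphi_j\Big\|_{H^s}\lesssim R^s|c|,\qquad[\varphi_j]\lesssim\sigma_j,\qquad R^{2s}\sum_j\sigma_j^{-2}\simeq N. \tag{16}$$
We claim that the minimax squared $L^2(G)$ risk is then $\gtrsim R^{-2s}$.

Put $\theta_j=\eta N^{-1/2}\sigma_j^{-1}$, and for $\omega\in\{0,1\}^M$ let
$$f_\omega=f_*+\sum_j\omega_j\theta_j\varphi_j.$$
Then $\sum\theta_j^2\simeq\eta^2R^{-2s}$, so $\|f_\omega-f_*\|_{H^s}\lesssim\eta$. For small $\eta$, all $f_\omega$ therefore lie in $\mathcal F$.

If $\omega$ and $\omega'$ differ in one coordinate, Lemma 7(iii) gives $\mathrm{KL}(\mathbb P_{f_\omega},\mathbb P_{f_{\omega'}})\lesssim\eta^2$. By Pinsker's inequality, their total variation distance is at most $1/2$ for small $\eta$. Apply Bessel's inequality, and then the two-point bound in each coordinate (see [T, Chapter 2]):
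$$2^{-M}\sum_\omega\mathbb E_{f_\omega}\|\hat f-f_\omega\|_{L^2(G)}^2\gtrsim\sum_j2^{-M}\sum_\omega\mathbb E_{f_\omega}\big(\langle\hat f-f_*,\varphi_j\rangle-\omega_j\theta_j\big)^2\gtrsim\sum_j\theta_j^2.$$
Here the inner product is that of the chosen measure. This proves the claim.

In each construction below, the first bound in (16) is immediate for integer orders, by disjointness of supports or orthogonality. It follows for $s$ by interpolation.

### 7.2 The interior bound

Fix a ball $G\subset K$. Take $\psi=\partial_1\Psi$ with $\Psi\in C_c^\infty(\mathbb R^d)$ and $\|\psi\|=1$. Choose $M\simeq R^d$ functions
$$\varphi_j=R^{d/2}\psi(R(\cdot-x_j))$$
such that the corresponding rescaled copies of $\Psi$ have disjoint supports in $G$. One integration by parts gives
$$\Big[\sum_jc_j\varphi_j\Big]\lesssim\Big\|\sum_jc_j\varphi_j\Big\|_{H^1(\mathcal O)^*}\lesssim|c|/R. \tag{17}$$
So (16) holds with $\sigma_j=1/R$ and $R^{2s+2+d}\simeq N$. This proves the lower bound in Theorem 2(b), and the lower bound in Theorem 2(a) for $d\ge3$.

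### 7.3 The boundary bound for $d=1$

Take the single function $\varphi=R^{1/2}\psi(Rx)$, where $\psi\in C_c^\infty(0,1)$ and $\|\psi\|=1$. For $u,v$ as in the definition of $[\cdot]$, the Neumann condition gives $|u'(x)|\lesssim x$ and $|v'(x)|\lesssim x^{1/2}$. Hence
$$[\varphi]\lesssim R^{1/2}\int_0^{1/R}x^{3/2}\,dx\lesssim R^{-2}.$$
So (16) holds with $R^{2s+4}\simeq N$, and then $R^{-s}\simeq r_N$.

### 7.4 The boundary bound for $d=2$

Parametrise one boundary component by arc length $z\in\mathbb R/L\mathbb Z$, and use the coordinates $(z,t=\rho)$ in its collar. Take $\Psi\in C_c^\infty(0,1)$ with $\|\Psi''\|=1$. For $1\le k,n\le\rho_0R/2$ put
$$\Phi_{kn}=R^{-3/2}\sqrt{2/L}\,\cos(2\pi kz/L)\,\Psi(Rt-n),\qquad\varphi_{kn}=\partial_t^2\Phi_{kn}.$$
The $\varphi_{kn}$ are orthonormal for $dz\,dt$.

Drop the indices $k,n$. We have $Z_i\varphi=\partial_t^2\Phi^{(i)}$, where
$$\Phi^{(0)}=\Phi,\qquad\Phi^{(1)}=\partial_z\Phi,\qquad\Phi^{(2)}=t\partial_t\Phi-2\Phi.$$
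These three functions have compact support in the open collar and $L^2$ norm $\lesssim(k+n)R^{-2}$.

Formulas (7) and (8) hold in the collar. For $u,v$ as in the definition of $[\cdot]$, integration by parts gives
$$\int\varphi\,\nabla u\cdot\nabla v\,dx=-\int v\,T_u\varphi\,dx=-\sum_{i=0}^2\iint\Phi^{(i)}\,\partial_t^2\big(\mathsf j\,J_i[u]\,v\big)\,dz\,dt.$$
By (8) and (E1), $\|\mathsf j\,J_i[u]\,v\|_{H^2}\lesssim1$. Thus $[\varphi_{kn}]\lesssim\sigma_{kn}:=(k+n)R^{-2}$, and
$$\sum_{k,n}\sigma_{kn}^{-2}=R^4\sum_{k,n}(k+n)^{-2}\simeq R^4\log R.$$
So (16) holds with $R\simeq(N/\log N)^{1/(2s+4)}$, and again $R^{-s}\simeq r_N$. This completes the proof of Theorem 2. ∎

### 7.5 Proof of Corollary 4

Use the family $f_\omega$ of §7.2. By the Varshamov–Gilbert lemma there is $\Omega\subset\{0,1\}^M$ with $\log|\Omega|\gtrsim R^d$ and pairwise Hamming distances at least $M/8$.

For distinct $\omega,\omega'\in\Omega$, the difference $h=f_\omega-f_{\omega'}$ is supported in $G$. It satisfies $\|h\|\simeq\eta R^{-s}$ and $\|\nabla h\|\simeq R\|h\|$. Theorem 1(a) gives
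$$\|P_{f_\omega}-P_{f_{\omega'}}\|_{H^2\to H^2}\gtrsim\eta R^{1-s}\simeq\eta N^{-(s-1)/(2s+2+d)}.$$
By (17) and Lemma 7(iii), the pairwise divergences are $\lesssim\eta^2NR^{-2s-2}\simeq\eta^2R^d$.

Fano's inequality [T] shows that every test between these hypotheses has maximal error probability at least $1-C\eta^2-o(1)$. An estimator whose error is less than half the separation identifies $\omega$. Taking $\eta$ small proves the lower bound.

For $d\ge3$, let $\hat f\in\mathcal F$ be the estimator in (15) for the $L^2(\mathcal O)$ loss. Theorem 1(a) and interpolation give
$$\|P_{\hat f}-P_f\|_{H^2\to H^2}\lesssim\|\hat f-f\|_{H^1}\lesssim\|\hat f-f\|^{1-1/s}=O_P\big(N^{-(s-1)/(2s+2+d)}\big).\qquad∎$$
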